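\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Magnetic Action Rigidity]{Marked Magnetic Action Rigidity\\ in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The marked action spectrum of an exact Anosov magnetic system is the magnetic counterpart of the marked length spectrum. We show that it determines the system up to gauge on every closed oriented surface, and on closed three-manifolds as soon as one of the two systems satisfies a pointwise negativity condition on its magnetic curvature. The systems need not be close, conformal or pinched. The main step is a sharp integral inequality for Lagrangian spheres in the space of magnetic geodesics.
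\end{abstract}

\maketitle

\section{Introduction}

Given a closed connected manifold $M$, an \emph{exact magnetic system} on $M$ is a pair $(g,\alpha)$ formed by a smooth Riemannian metric and a smooth $1$-form. Its Lorentz force $Y$ is defined by $\ip{Yv}{w}=d\alpha(v,w)$, and the unit speed solutions of $D_t\dot\gamma=Y\dot\gamma$ form the \emph{magnetic flow} $\varphi_t\colon SM\to SM$. If this flow is Anosov, each non-trivial free homotopy class $c$ contains exactly one closed orbit $\gamma_c$. The \emph{marked action spectrum} is the map
\[
c\mapsto \A_{g,\alpha}(c)=\operatorname{Length}_g(\gamma_c)-\int_{\gamma_c}\alpha .
\]
Two systems are \emph{gauge equivalent} if $(g_1,\alpha_1)=(\phi^*g_2,\phi^*\alpha_2+d\psi)$ for a diffeomorphism $\phi$ homotopic to the identity and a smooth function $\psi$. Such systems have the same spectrum. Mu\~noz-Thon and Richardson \cite{MTR25} asked whether the converse holds, which is the magnetic form of the Burns--Katok conjecture \cite{BK85}, and they constructed the normal operator of the linearized problem. With Beaufort \cite{BMTR26}, they then obtained a positive answer for conformal metrics, and for systems close to one whose ray transform $I_2$ is s-injective. This injectivity is known on Anosov surfaces \cite{Ain15} and under curvature conditions in higher dimensions \cite{MTR25,Bea26}.

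In this paper, we treat the global problem in dimensions two and three. For orthonormal vectors $v,e$, let $K(v,e)$ be the sectional curvature of $g$ and let
\[
\sec^{\mu}(v,e)=K(v,e)-\ip{(\nabla_eY)v}{e}+\tfrac34\ip{Yv}{e}^2+\tfrac14|Ye|^2
\]
be the \emph{magnetic sectional curvature} of Assenza \cite{Ass24}. We will use the condition
\begin{equation}\label{eq:H}
\sec^{\mu}(v,e)+\tfrac14\ip{Yv}{e}^2<0\qquad\text{for all orthonormal }v,e .
\end{equation}
It implies that the flow is Anosov \cite[Appendix A]{AMRT25} and, by averaging over $\pm v$, that $K<0$.

\begin{thm}\label{thm:3d}
Let $M$ be a closed connected three-manifold and let $(g_2,\alpha_2)$ satisfy \eqref{eq:H}. Then every Anosov magnetic system $(g_1,\alpha_1)$ on $M$ with the same marked action spectrum is gauge equivalent to $(g_2,\alpha_2)$.
\end{thm}

No curvature assumption is made on $(g_1,\alpha_1)$. Condition \eqref{eq:H} holds for any negatively curved metric together with any $C^1$-small field $d\alpha$. It is weaker than the injectivity criterion for $I_2$ in \cite[Theorem 1.1]{Bea26}, which in dimension three has $\frac9{10}$ in place of $\frac14$. Thus the local result that \cite{BMTR26} derives from that criterion becomes global in this dimension. For $\alpha_1=\alpha_2=0$, the theorem contains the three-dimensional case of the Burns--Katok conjecture.

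On surfaces the curvature assumption can be dropped.

\begin{thm}\label{thm:2d}
Two exact Anosov magnetic systems on a closed connected oriented surface with the same marked action spectrum are gauge equivalent.
\end{thm}

The action density $1-\alpha(v)$ need not be cohomologous to a positive function, so equal spectra do not directly give a conjugacy. We work instead with the spaces of orbits on the universal cover, introduced in Section~\ref{sec:prelim}. In Section~\ref{sec:reg} we show, in any dimension, that equal spectra produce a $C^1$ symplectomorphism $h$ between these spaces. The orbits of the first system through a point form a Lagrangian sphere, and we must prove that $h$ sends it to a sphere of the same kind. In Section~\ref{sec:ineq} we attach a total curvature to such images and bound it by $4\pi$. In Section~\ref{sec:3d} we show that the average of this total curvature is at least $4\pi$, and the equality case gives Theorem~\ref{thm:3d}. Theorem~\ref{thm:2d} is proved in Section~\ref{sec:2d}, by combining Section~\ref{sec:reg} with results of Echevarr\'ia Cuesta \cite{EC24} and of \cite{BMTR26}.

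Finally, let us comment on related work. For geodesic flows, rigidity was proved on surfaces in \cite{Ota90,Cro90,GLP25}, for locally symmetric metrics in \cite{Ham99,BCG95}, and locally in \cite{GL19}. The lengths of magnetic geodesics on surfaces are studied in \cite{AdSMRT24}. Our use of Jensen's inequality against a Gauss--Bonnet identity follows Croke's argument for surfaces \cite{Cro90}, and the Gauss--Bonnet theorem plays a comparable role in Kleiner's three-dimensional isoperimetric inequality \cite{Kle92}. The cross ratio and its symplectic meaning come from \cite{Ota92,Ham99}. Regularity of conjugacies of contact Anosov flows was obtained in dimension three in \cite{FO87}, and under a bunching condition in \cite{GRH}. The classification of saddles in Section~\ref{sec:ineq} is that of persistent homology in degree zero \cite{EH10}. Our method does not cover $\dim M\ge4$, and we do not know if \eqref{eq:H} can be relaxed to $\sec^\mu<0$.

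\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed manifold that admits a negatively curved metric, $X$ is its universal cover, and $\Gamma=\pi_1(M)$. We write $\partial X$ for the Gromov boundary and $\pi$ for footpoint projections. In this section $(g,\alpha)$ is an Anosov magnetic system, lifted to $X$ when needed.

\subsection{Magnetic Jacobi fields}

On the normal bundle of an orbit $\gamma$ we use the metric connection $J'=(D_tJ-\frac12YJ)^\perp$. The normal components of variations through orbits are the solutions of
\[
J''+\mathcal KJ=0,
\]
where $\mathcal K$ is symmetric and $\ip{\mathcal Ke}{e}=\sec^\mu(\dot\gamma,e)$ for unit $e$, see \cite{AMRT25}. We call them \emph{Jacobi fields}. If $\sec^\mu<0$, then $|J|$ is strictly convex wherever $J\neq0$.

Let $\vartheta$ be the $1$-form on $SX$ given at $v$ by $\pi^*(v^\flat-\alpha)$. Its integral over an orbit segment is the action of the segment. The kernel of $d\vartheta$ is the flow direction, and on Jacobi fields $d\vartheta$ induces the symplectic form $\omega(J,I)=\ip{J'}{I}-\ip{J}{I'}$. The Liouville measure $\mu$ is the product of $dt$ and the symplectic volume.

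A \emph{Hamilton--Jacobi field} is a local unit vector field $w$ with $dw^\flat=d\alpha$. Its integral curves are orbits, and the Jacobi fields of this family satisfy $J'=UJ$, where $U$ is the symmetric part of $\nabla w$ on $w^\perp$.

\subsection{The space of orbits}

Let $\G$ be the space of orbits in $SX$.

\begin{lemma}\label{lem:orbits}
\begin{enumerate}[(i)]
\item There is $\psi\in C^\infty(X)$ with $\sup|\alpha+d\psi|<1$. Any two distinct points of $X$ are joined by a unique orbit segment, which minimizes the action.
\item The endpoint map is a homeomorphism from $\G$ onto the set of pairs $(\xi,\eta)$ of distinct points of $\partial X$. The weak stable leaves are the sets where $\eta$ is constant, the weak unstable leaves are those where $\xi$ is constant, and each leaf is a Lipschitz graph over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weak bundles are transverse to the vertical and there are no conjugate points \cite{PP94}. The function $\psi$ exists because an Anosov level lies above the Ma\~n\'e critical value of the universal cover \cite{BP02}. The orbits are then the geodesics of the Randers metric $|v|-(\alpha+d\psi)(v)$, which is uniformly equivalent to $g$. The Finsler Cartan--Hadamard theorem gives (i). In particular, orbits are uniform quasigeodesics.

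A weak leaf is complete and uniformly transverse to the fibers, so it covers $X$ and is a Lipschitz graph. Transversality also shows that Jacobi fields vanishing at a point grow exponentially in both directions. Hence
\begin{equation}\label{eq:angle}
\text{a set of bounded diameter is seen from far away under a small angle,}
\end{equation}
and distinct orbits through a point have distinct endpoints. This identifies the leaves. Two orbits with the same endpoints stay at bounded distance in one weak stable leaf in the past, so they coincide. Every pair $(\xi,\eta)$ is reached by a limit of segments. Continuity and properness follow from the Morse lemma.
\end{proof}

Thus $(\G,\omega)$ is a symplectic manifold with a H\"older Lagrangian splitting $T\G=E^s\oplus E^u$, and $T_\gamma\G$ is the space of Jacobi fields along $\gamma$. For $v\in SX$, the \emph{chart at $v$} is the chart of $\G$ given by a transversal of fixed small size at $v$, in exponential coordinates. By cocompactness, estimates in these charts are uniform in $v$.

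Let $V(t)\subset T_\gamma\G$ be the Lagrangian subspace of Jacobi fields vanishing at time $t$. In a parallel orthonormal frame, let $P(t)$ be the invertible matrix formed by a basis of stable Jacobi fields. Every Jacobi field can be written as
\begin{equation}\label{eq:S}
J(t)=P(t)\big(x+S(t)y\big),\qquad S(t)=\int_{-\infty}^t (P^\top P)^{-1}d\tau .
\end{equation}
Here $x\in E^s$ is the stable component of $J$, and $y=\omega(J,\cdot)\in (E^s)^*$. The quadratic form $S(t)$ on $(E^s)^*$ has positive definite derivative, and it increases from $0$ to $\infty$ as $t$ runs over $\R$. Moreover,
\begin{equation}\label{eq:V}
V(t)=\{x=-S(t)y\},\qquad |J'(t)|^2=\dot S(t)(y,y)\quad\text{for }J\in V(t).
\end{equation}

\subsection{The cross ratio}

Let $\gamma=(\xi,\eta)$ and $\gamma'=(\xi',\eta')$, with $\xi\ne\eta'$ and $\xi'\neq\eta$. Take a loop in $SX$ that visits the orbits $(\xi,\eta)$, $(\xi',\eta)$, $(\xi',\eta')$, $(\xi,\eta')$ in this order, each leg lying in a weak leaf, and set $\Delta(\gamma,\gamma')=\oint\vartheta$. Since $\vartheta$ is exact on each leaf, $\Delta$ is well defined, continuous and $\Gamma$-invariant.

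By Stokes' theorem, $\Delta$ is the symplectic area of a quadrilateral in $\G$. If $z,z'$ are at distance $\delta$ in a chart, the sides of this quadrilateral have length $O(\delta)$, and their tangents are $O(\delta^\eps)$-close to $E^s_z$ or $E^u_z$, where $\eps\in(0,1]$ is a H\"older exponent of the splitting. Therefore (compare \cite[Appendix B]{Liv04})
\begin{equation}\label{eq:exp}
\Delta(z,z')=q_z(z'-z)+O(|z'-z|^{2+\eps}),\qquad q_z(\zeta)=\omega(\zeta^s,\zeta^u).
\end{equation}
The quadratic form $q_z$ is non-degenerate and $\eps$-H\"older in $z$.

Given two Anosov systems, we mark their objects with the indices $1$ and $2$. The \emph{boundary correspondence} is the $\Gamma$-equivariant homeomorphism $h\colon\G_1\to\G_2$ that preserves endpoints.

\begin{lemma}\label{lem:cr}
If the marked action spectra agree, then $\Delta_2(h\gamma,h\gamma')=\Delta_1(\gamma,\gamma')$.
\end{lemma}

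\begin{proof}
We follow \cite{Ota92}. Let $\gamma,\gamma'$ be the axes of $c,c'\in\Gamma$, with four distinct endpoints. In $SM$, the orbits $(\xi,\eta')$ and $(\xi',\eta)$ are heteroclinic between the two closed orbits. Truncate them and join their ends by short arcs in the weak leaves of the closed orbits, so as to get a pseudo-orbit in the class $c^kc'^k$ whose jumps tend to $0$ as $k\to\infty$. The integral of $\vartheta$ over it is $k\A(c)+k\A(c')-\Delta(\gamma,\gamma')$. By the closing lemma it is shadowed by the closed orbit of the same class, at a distance that decays exponentially away from the jumps. Stokes' theorem then gives
\[
\Delta(\gamma,\gamma')=\lim_{k\to\infty}\big(k\A(c)+k\A(c')-\A(c^kc'^k)\big).
\]
Such pairs of axes are dense, and the lemma follows.
\end{proof}

\section{Regularity of the Boundary Correspondence}\label{sec:reg}

In this section the dimension of $M$ is arbitrary, and we fix two Anosov systems with the same marked action spectrum.

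\begin{prop}\label{prop:C1}
The map $h$ is a $C^1$ symplectomorphism, and $dh$ preserves $E^s$ and $E^u$.
\end{prop}

Orbits are affine lines, so a partition of unity gives a continuous equivariant map $\Psi\colon S_1X\to S_2X$ covering $h$. We read $h$ in the charts at $v$ and $\Psi(v)$, where $h$ and $h^{-1}$ are uniformly continuous. They are in fact uniformly H\"older. Indeed, points that are $e^{-Ck}$-close stay close for a time $k$ in both directions, and orbits that stay close for such a time are $O(e^{-ck})$-close.

We first show that a mild bound on the distortion at a single small scale is enough. Let $d=\dim\G$. An \emph{$(N,\delta)$-frame} at $z_0$ consists of points $z_1,\dots,z_d$ such that
\[
|z_j-z_0|\le N\delta,\qquad |hz_j-hz_0|\le N\delta,
\]
and such that the matrix with columns $z_j-z_0$ has an inverse of norm at most $N/\delta$.

\begin{lemma}\label{lem:frame}
There is $N_0$ with the following property. If there is an $(N,\delta)$-frame at $z_0$ with $N\ge N_0$ and $N^{40}\delta^\eps\le1$, then $h$ is $C^1$ near $z_0$.
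\end{lemma}

\begin{proof}
Let $q_1,q_2$ be the bilinear forms from \eqref{eq:exp} at $z_0$ and $hz_0$. Suppose that $z,z'$ are $r$-close to $z_0$ and that their images are $r$-close to $hz_0$. Lemma~\ref{lem:cr} and polarization give
\begin{equation}\label{eq:pol}
|q_2(hz-hz_0,hz'-hz_0)-q_1(z-z_0,z'-z_0)|\le Cr^{2+\eps}.
\end{equation}
Let $A$ be the linear map with $A(z_j-z_0)=hz_j-hz_0$, so that $\|A\|\le CN^2$. Taking $r=N\delta$ gives $\|q_2(A\cdot,A\cdot)-q_1\|\le CN^5\delta^\eps$, and hence $\|A^{-1}\|\le CN^2$. Now suppose that $|z-z_0|\le2\delta$ and $|hz-hz_0|\le N^3\delta$. Applying \eqref{eq:pol} with $z'=z_j$ and $r=N^3\delta$, we find
\begin{equation}\label{eq:lin}
|hz-hz_0-A(z-z_0)|\le CN^{12}\delta^{1+\eps}.
\end{equation}
This implies $|hz-hz_0|<N^3\delta$. By connectedness, \eqref{eq:lin} holds whenever $|z-z_0|\le 2\delta$. So far we only used $N\ge N_0$ and $N^{13}\delta^\eps\le1$.

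For $|z-z_0|\le\delta$, let $A_j(z)$ be the matrix of difference quotients of $h$ at $z$ with step $\delta_j=2^{-j}\delta$. By \eqref{eq:lin}, $\|A_0(z)\|\le N^3$. As long as $\|A_j(z)\|\le 2N^3$, the coordinate directions form a $(2N^3,\delta_j)$-frame at $z$, and \eqref{eq:lin} gives $\|A_{j+1}(z)-A_j(z)\|\le CN^{36}\delta_j^\eps$. These errors sum to less than $1$, so the induction never stops. Hence $A_j$ converges uniformly, and by \eqref{eq:lin} its limit is the differential of $h$.
\end{proof}

To produce frames we use Lyapunov exponents. Let $v_m=\varphi_m(v)$ for $m\in\mathbb Z$, and let $\gamma$ be the orbit of $v$. For points near $\gamma$ and vectors tangent at $\gamma$, we write $|\cdot|_m$ for the norm in the chart at $v_m$. We use the same notation on $\G_2$, with the chart at $\Psi(v_m)$. The changes of charts are uniformly $C^2$, and their differentials define two continuous cocycles over the time-one map of the first flow.

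Assume that $v$ is two-sided Oseledets regular for both cocycles. Then $E^s=\bigoplus E^s_\lambda$ and $E^u=\bigoplus E^u_\lambda$, where $\lambda>0$. Non-zero vectors in $E^s_\lambda$ and $E^u_\lambda$ have norms $e^{-\lambda m+o(|m|)}$ and $e^{\lambda m+o(|m|)}$ respectively, and $\omega$ pairs $E^s_\lambda$ non-degenerately with $E^u_\lambda$.

We need three standard facts from Pesin theory \cite{Rue79,BP07}. In (b) and (c), $\kappa>0$ is fixed, $n$ is large, and $m_0\le m$ are times of size $O(n)$.
\begin{enumerate}[(a)]
\item For $z\neq\gamma$ in the stable leaf, $\chi(z)=-\lim_{m\to\infty}\frac1m\log|z|_m$ is one of the exponents $\lambda$. There is a non-zero $\zeta\in E^s_\lambda$ such that $|z-\zeta|_m$ decays at an exponential rate larger than $\lambda$.
\item If $\chi(z)\ge\lambda$ and $|z|_{m_0}\le e^{-\kappa n}$, then $|z|_m\le e^{-\lambda(m-m_0)+o(n)}$.
\item If $0\ne\zeta\in E^s_\lambda$ and $|\zeta|_{m_0}\le e^{-\kappa n}$, then there is $z$ in the stable leaf with $\chi(z)=\lambda$ and $|z-\zeta|_m\le e^{-\kappa n/2}|\zeta|_m$.
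\end{enumerate}
The coordinates of $z$ satisfy the linearized recursion up to a quadratic error. Statement (a) follows by variation of constants, and (c) by the Lyapunov--Perron contraction with a weight of rate slightly larger than $\lambda$. Statement (b) is the estimate on strong stable manifolds. The same facts hold for the second system, and for unstable leaves with time reversed.

\begin{lemma}\label{lem:rates}
For all $z\neq\gamma$ in the stable or unstable leaf of $\gamma$, we have $\chi_2(hz)=\chi_1(z)$.
\end{lemma}

\begin{proof}
Otherwise, let $\lambda$ be the least value of $\min(\chi_1(z),\chi_2(hz))$ among the points where the two rates differ. By symmetry, we may assume that it is attained at a point $z$ of the stable leaf with $\chi_1(z)=\lambda<\lambda'=\chi_2(hz)$. Take $\zeta$ as in (a), and $\zeta'\in E^u_\lambda$ with $\omega(\zeta,\zeta')=1$.

Fix a small $\kappa>0$, and set $\zeta_n=e^{-2\lambda n}\zeta'$ and $m_0=\lfloor(2-\kappa)n\rfloor$. Then $|\zeta_n|_{m_0}=e^{-\kappa\lambda n+o(n)}$. By (c), there is a point $z_n$ of the unstable leaf with $\chi_1(z_n)=\lambda$ that approximates $\zeta_n$ with exponentially small relative error for $0\le m\le m_0$. At time $n$, both $z$ and $z_n$ have size $e^{-\lambda n+o(n)}$. Hence \eqref{eq:exp} gives
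\[
|\Delta_1(z,z_n)|=(1+o(1))e^{-2\lambda n}.
\]

By the minimality of $\lambda$ we have $\chi_2(hz_n)\ge\lambda$, and by H\"older continuity $|hz_n|_{m_0}$ is exponentially small in $n$. So for $0\le k\le m_0$,
\[
|hz_n|_k\le e^{-\lambda(m_0-k)+o(n)},\qquad |hz|_k\le e^{-\lambda'k+o(n)}.
\]
Using \eqref{eq:exp} at time $k=\lfloor\lambda m_0/(\lambda+\lambda')\rfloor$, we obtain
\[
|\Delta_2(hz,hz_n)|\le\exp\Big(-2\lambda n\,\frac{(2-\kappa)\lambda'}{\lambda+\lambda'}+o(n)\Big).
\]
For small $\kappa$ the fraction exceeds $1$, which contradicts Lemma~\ref{lem:cr}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C1}]
The orbits near which $h$ is not $C^1$ form a compact invariant subset of $S_1M$. If it is non-empty, it carries an invariant probability measure, so it contains a point $v$ that is regular for both cocycles.

Let $\zeta_1,\dots,\zeta_d$ be a basis adapted to the Oseledets splitting, and let $\delta=e^{-n}$. If $\zeta_j\in E^s_\lambda$, put $m_0=-\lfloor(1-\kappa)n/\lambda\rfloor$, so that $|\delta\zeta_j|_{m_0}=e^{-\kappa n+o(n)}$. By (c), there is $z_j$ with $\chi_1(z_j)=\lambda$ and $|z_j-\delta\zeta_j|_0=o(\delta)$. Lemma~\ref{lem:rates}, H\"older continuity and (b) give $|hz_j|_0\le\delta^{1-\kappa-o(1)}$. We treat the unstable vectors in the same way. For large $n$, this is a $(\delta^{-2\kappa},\delta)$-frame at $\gamma$. If $80\kappa<\eps$, Lemma~\ref{lem:frame} shows that $h$ is $C^1$ near $\gamma$, a contradiction.

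Thus $h$ is $C^1$. It preserves both foliations, and $dh$ preserves $q$ by \eqref{eq:exp} and Lemma~\ref{lem:cr}. Since $E^s$ and $E^u$ are Lagrangian, $dh$ is symplectic.
\end{proof}

\begin{cor}\label{cor:vol}
There is a $C^1$ orbit equivalence $\Psi\colon S_1M\to S_2M$ covering $h$, which is smooth if $h$ is smooth. Moreover, $\mu_1(S_1M)=\mu_2(S_2M)$.
\end{cor}

\begin{proof}
We can now choose $\Psi$ as regular as $h$. Replace it by $\frac1T\int_0^T\Psi(\varphi_tv)dt$, the average being taken in the affine structure of the orbit. For large $T$, the result has positive derivative along orbits, so it is an orbit equivalence.

Let $\tau>0$ be its derivative along orbits, and set $u=\tau\,(1-\alpha_2)\circ\Psi-(1-\alpha_1)$, where $1$-forms are viewed as functions on unit tangent bundles. The integral of $u$ over each closed orbit vanishes. Periodic measures are dense among invariant measures \cite{Sig72}, so $\int u\,d\mu_1=0$. Since $h$ is symplectic, $\Psi^*\mu_2=\tau\mu_1$. Finally $\int\alpha_i\,d\mu_i=0$ by parity, and hence $\int u\,d\mu_1=\mu_2(S_2M)-\mu_1(S_1M)$.
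\end{proof}

\section{An Integral Inequality for Lagrangian Spheres}\label{sec:ineq}

In this section $\dim M=3$, and we work with a single system satisfying \eqref{eq:H}. Time along its orbits is denoted by $s$.

We call a Lagrangian plane $\Lambda\subset T_\gamma\G$ \emph{focusing} if it has the form $\{x=-S_0y\}$ with $S_0$ positive definite. By \eqref{eq:S}, its \emph{focal times}, at which some non-zero $J\in\Lambda$ vanishes, are the roots of $\det(S(s)-S_0)$. There are exactly two of them, $\sigma_1\le\sigma_2$, counted with multiplicity. We define a density on $\Lambda$ by
\[
\F(J_1\wedge J_2)=\min_{\sigma_1\le s\le\sigma_2}|J_1'(s)\wedge J_2'(s)| .
\]
The orbits through a point form a Lagrangian sphere on which $\F$ is the round area element. The main result of this section is that these spheres maximize $\int\F$.

\begin{thm}\label{thm:ineq}
Let $L\subset\G$ be a $C^1$ embedded Lagrangian two-sphere whose tangent planes are all focusing. Then $\int_L\F\le4\pi$.
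\end{thm}

We begin with a pointwise bound. Given a basis $J_1,J_2$ of $\Lambda$, we write $\det J$ and $\det J'$ for determinants in a parallel orthonormal frame, oriented so that $\det J>0$ for $s>\sigma_2$.

\begin{lemma}\label{lem:point}
We have $\det J'>0$ on $[\sigma_1,\sigma_2]$. If $\sigma_1<\sigma_2$ and $J_j(\sigma_j)=0$ for $j=1,2$, then $\F(J_1\wedge J_2)>|J_1'(\sigma_1)|\,|J_2'(\sigma_2)|$.
\end{lemma}

\begin{proof}
If $\sigma_1=\sigma_2$, then $\det J\sim(s-\sigma_1)^2\det J'(\sigma_1)$, and the claim is clear. Otherwise, take the basis in the statement. On $(\sigma_1,\sigma_2)$ we have $\det J<0$, the norm $|J_1|$ increases, and $|J_2|$ decreases. Since $\omega(J_1,J_2)=0$,
\[
\det J\,\det J'=\ip{J_1}{J_1'}\ip{J_2}{J_2'}-\ip{J_1}{J_2'}^2\le\ip{J_1}{J_1'}\ip{J_2}{J_2'}<0 .
\]
As $|\det J|\le|J_1||J_2|$, it follows that $\det J'\ge\big|\frac{d}{ds}|J_1|\big|\cdot\big|\frac{d}{ds}|J_2|\big|$. This extends to the endpoints with one-sided derivatives. We conclude by the strict convexity of $|J_1|$ and $|J_2|$.
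\end{proof}

\subsection{A magnetic Gauss--Bonnet formula}

Orient $X$ and write $Yv=B\times v$. Let $G$ be the Einstein tensor, so that $\ip{Gn}{n}=-K(n^\perp)$ for unit $n$. For a unit vector $w$, put $b=\ip{B}{w}$, define a vector $\beta$ by $\ip{\beta}{e}=\ip{\nabla_eB}{w}$, and set
\[
Z(w)=Gw-\tfrac14b^2w-bB+w\times\beta .
\]

\begin{lemma}\label{lem:GB}
If $w$ is a Hamilton--Jacobi field, then $(\det U)w-Z(w)$ is divergence free. If $w$ is defined near the boundary of a ball $D$ and has degree one there, the flux of this field through $\partial D$ is $4\pi$.
\end{lemma}

\begin{proof}
By the Gauss equation, the plane bundle $w^\perp$ with the projected connection has curvature form
\[
\Theta(e,f)=\ip{w}{\nabla_ew\times\nabla_fw}-\ip{Gw}{e\times f}.
\]
This form is closed, and its integral over $\partial D$ is $4\pi$ times the degree. On $w^\perp$ we have $\nabla_ew=Ue+\frac b2w\times e$, while $\nabla_ww=B\times w$. Hence the first term of $\Theta$ equals
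\[
\big(\det U+\tfrac14b^2\big)\,\iota_w\vol+w^\flat\wedge\ip{B}{\nabla w}.
\]
Now $\ip{B}{\nabla w}=db-\beta^\flat$ and $dw^\flat=\iota_B\vol$, so
\[
w^\flat\wedge\ip{B}{\nabla w}=-d(bw^\flat)+\iota_{bB-w\times\beta}\vol .
\]
Therefore $\Theta$ is the flux form of $(\det U)w-Z(w)-\curl(bw)$.
\end{proof}

The full strength of \eqref{eq:H} is used only in the next lemma.

\begin{lemma}\label{lem:mono}
For distinct unit vectors $w_\pm$ at the same point, $\ip{Z(w_+)-Z(w_-)}{w_+-w_-}>0$.
\end{lemma}

\begin{proof}
Write $w_\pm=tv\pm cn$, with $v,n$ orthonormal, $c>0$, $t\ge0$ and $t^2+c^2=1$. Put $e=n\times v$, $B_v=\ip Bv$ and $B_n=\ip Bn$. Then
\[
\ip{Yv}{e}=B_n,\qquad |Ye|^2=B_v^2+B_n^2,\qquad \ip{(\nabla_eY)v}{e}=\ip{\nabla_eB}{n}.
\]
Expanding the four terms of $Z$ gives
\[
\frac{\ip{Z(w_+)-Z(w_-)}{n}}{2c}=-K(v,e)-\tfrac14\big(t^2B_v^2+c^2B_n^2\big)-B_n^2+t\ip{(\nabla_eY)v}{e}.
\]
Condition \eqref{eq:H} for $(\pm v,e)$ reads $-K(v,e)>|\ip{(\nabla_eY)v}{e}|+B_n^2+\frac14(B_v^2+B_n^2)$. So the right-hand side is positive.
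\end{proof}

\subsection{Merging saddles}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Only $d\alpha$ is relevant, so by Lemma~\ref{lem:orbits} we may assume $|\alpha|\le\theta<1$ on $X$. The action $a(x,y)$ of the orbit from $x$ to $y$ is then a Finsler distance. We write $\gamma_z$, $z\in S^2$, for the orbits in $L$.

\emph{Step 1: a generating family.} Identify $X$ with $\R^3$, and let $D$ be a closed coordinate ball whose interior contains all the arcs $\gamma_z([\sigma_1,\sigma_2])$. The orbits in $L$ sweep out a $C^1$ submanifold of $SX$ on which $\vartheta$ is exact. A very negative level set of a primitive projects to an immersed surface $p\colon S^2\to X$, such that $\gamma_z$ passes through $p(z)$ before it meets $D$. The tangent plane at $p(z)$ is the kernel of $\dot\gamma_z^\flat-\alpha$. So the surface is $C^2$, and its angle with $\dot\gamma_z$ is bounded below in terms of $\theta$ only. We parametrize it by a $C^2$ map, and set
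\[
f_y(z)=a(p(z),y),\qquad y\in D .
\]
A point $z$ is critical for $f_y$ exactly when the orbit from $p(z)$ to $y$ starts in the direction $\dot\gamma_z$ or in its mirror image through the tangent plane. By \eqref{eq:angle}, the second case is excluded if the surface is far enough. Thus $z$ is critical if and only if $y=\gamma_z(s)$ for some $s$, and we then write $w_z=\dot\gamma_z(s)$. Distinct critical points have distinct vectors $w_z$. By the Morse index theorem, $z$ is a non-degenerate minimum for $s<\sigma_1$, a non-degenerate saddle for $\sigma_1<s<\sigma_2$, and a non-degenerate maximum for $s>\sigma_2$. Furthermore,
\begin{equation}\label{eq:HJ}
|d_yf_y(z)+\alpha|=1\ \text{ for all }z,\qquad d_yf_y(z)=w_z^\flat-\alpha\ \text{ for critical }z .
\end{equation}
In particular, $w_z$ is a Hamilton--Jacobi field along any local branch of non-degenerate critical points.

For $y$ near $\partial D$, the function $f_y$ is Morse and has no saddle, so it has exactly one maximum $z(y)$. The field $w=w_{z(y)}$ has degree one on $\partial D$. Indeed, it is the arrival direction from the interior point $\gamma_{z(y)}(\sigma_2)$, and we can slide this point to the center of $D$.

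These properties, and condition \eqref{eq:H} on a compact set, persist under small perturbations of $p$ in $C^2$ and of $(g,\alpha)$ in $C^\infty$. The integral $\int_L\F$ varies continuously. We may therefore assume that $p$, $g$, $\alpha$ and $f$ are real analytic. We will use the finiteness and stratification properties of subanalytic sets \cite{vdDM96}, and Stokes' theorem for them \cite{Paw85}.

\emph{Step 2: selecting critical points.} Call a non-degenerate saddle $z$ of $f_y$ \emph{merging} if the two sectors of $\{f_y>f_y(z)\}$ at $z$ lie in different connected components of this set. We give weight $+1$ to local maxima, $-1$ to merging saddles, and $0$ to the other critical points. If $f_y$ is Morse with distinct critical values, the weight of $z$ is the change in the number of components of $\{f_y>r\}$ as $r$ decreases through $f_y(z)$.

Fix $z$ and let $y=\gamma_z(s)$, with $\sigma_1<s<\sigma_2$. By \eqref{eq:HJ}, the function $f_y-f_y(z)$ is pointwise non-increasing in $s$. So the set $\{f_y>f_y(z)\}$ shrinks, each sector at $z$ staying inside the corresponding earlier one. A merging saddle thus remains merging as $s$ increases. It follows that there is $s^*(z)\in[\sigma_1,\sigma_2]$ such that, at non-focal times, the weight of $z$ is $\operatorname{sign}\det J$ for $s>s^*(z)$ and $0$ for $s<s^*(z)$. Here $J$ denotes the pair of Jacobi fields given by local coordinates $z$.

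Let $W\subset D$ be the set of $y$ for which $f_y$ has a degenerate critical point or two critical points with the same value. It is closed, subanalytic, and disjoint from $\partial D$. Its dimension is at most two, because the difference of two non-degenerate critical values has non-zero differential by \eqref{eq:HJ}. The weights are locally constant on $D\setminus W$, where we define
\[
\mathcal Z(y)=\sum_{z\text{ critical}}\operatorname{weight}(z)\,Z(w_z).
\]
This is a bounded subanalytic vector field, equal to $Z(w)$ near $\partial D$.

On each branch, $\dv w_z=\tr U=\partial_s\log|\det J|$. So Lemma~\ref{lem:GB} gives
\[
\det J\cdot\dv Z(w_z)=\partial_s(\det U\det J)=\partial_s\det J' .
\]
The volume element of $X$ pulls back to $|\det J|\,ds\,dz$. Changing variables and integrating in $s$, we obtain
\begin{equation}\label{eq:bulk}
\begin{split}
\int_{D\setminus W}\dv\mathcal Z&=\int_{\{s>s^*,\ \gamma_z(s)\in D\}}\partial_s\det J'\,ds\,dz\\
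&=\int_{\partial D}(\det U)\ip{w}{\nu}-\int_{S^2}\det J'(s^*)\,dz,
\end{split}
\end{equation}
where $\nu$ is the outer normal. The same change of variables shows that $\dv\mathcal Z$ is integrable.

\emph{Step 3: the jumps.} Degenerate critical points form a two-dimensional subset of $S^2\times D$. Hence the set of $y$ with infinitely many critical points has dimension at most one. Stratify $W$ so that, over each two-dimensional stratum $W_0$, the critical points form finitely many analytic branches, and any two critical values agree either everywhere or nowhere. Let $y_0\in W_0$, let $n$ be a unit normal, and let $\mathcal Z_\pm$ be the limits of $\mathcal Z$ from the side of $\pm n$. We claim that
\begin{equation}\label{eq:jump}
\ip{\mathcal Z_+-\mathcal Z_-}{n}\le0 .
\end{equation}

We consider each critical value $r$ of $f_{y_0}$ separately, and choose $\rho>0$ so that $[r-\rho,r+\rho]$ contains no other one. For $y\notin W$ near $y_0$, the total weight of the critical points with value in this interval is the difference between the numbers of components of $\{f_y>r-\rho\}$ and $\{f_y>r+\rho\}$. It is therefore the same on both sides of $W_0$. If $f_{y_0}$ has a single critical point at level $r$, all these points converge to it, and this level produces no jump.

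Otherwise, \eqref{eq:HJ} shows that the vectors $w_z$ at level $r$ have the same component tangent to $W_0$. So there are exactly two critical points $z_\pm$ at this level, and $w_{z_+}-w_{z_-}=2cn$ with $c>0$. Both are non-degenerate. Indeed, the image of the differential of $(z,s)\mapsto\gamma_z(s)$ contains $TW_0$ and the transverse vector $w_{z_\pm}$. By \eqref{eq:HJ} again, $z_+$ has the higher value on the side of $n$, and $z_-$ on the other side.

The weight of an extremum does not change, and neither does the total weight. So a jump occurs only if $z_\pm$ are both saddles, with one of them merging on one side and the other merging on the other side. Each of them then joins two distinct components of $\{f_{y_0}>r+\rho\}$. Consequently, on each side it is the higher saddle that is merging. The jump is $-\ip{Z(w_{z_+})-Z(w_{z_-})}{n}$, which is negative by Lemma~\ref{lem:mono}. This proves \eqref{eq:jump}.

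\emph{Step 4: conclusion.} The divergence theorem on the components of $D\setminus W$ and \eqref{eq:jump} give
\[
\int_{\partial D}\ip{Z(w)}{\nu}=\int_{D\setminus W}\dv\mathcal Z+\int_W\ip{\mathcal Z_+-\mathcal Z_-}{n}\le\int_{D\setminus W}\dv\mathcal Z .
\]
Combining this with \eqref{eq:bulk} and Lemmas~\ref{lem:point} and~\ref{lem:GB}, we find
\[
\int_L\F\le\int_{S^2}\det J'(s^*)\,dz\le\int_{\partial D}\ip{(\det U)w-Z(w)}{\nu}=4\pi. \qedhere
\]
\end{proof}

\section{Rigidity in Dimension Three}\label{sec:3d}

We now assume the hypotheses of Theorem~\ref{thm:3d}. By Proposition~\ref{prop:C1}, $dh$ identifies the coordinates $(x,y)$ of \eqref{eq:S} along $\gamma$ and $h\gamma$. Hence $S_1(t)$ and $S_2(s)$ are quadratic forms on the same plane, and $dh(V_1(t))=\{x=-S_1(t)y\}$ is focusing for the second system. Its focal times $\sigma_1(t)\le\sigma_2(t)$ are the roots of
\[
\det\big(S_2(s)-S_1(t)\big)=0 .
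\]
By the min-max principle, each $\sigma_j$ is an increasing, locally bi-Lipschitz bijection of $\R$. Thus $\dot\gamma(t)\mapsto\frac{d(h\gamma)}{ds}(\sigma_j(t))$ descends to a homeomorphism $\Psi_j\colon S_1M\to S_2M$. Since $h$ is symplectic, its Jacobian is $\dot\sigma_j$, which we regard as a function on $S_1M$. Writing $\langle\cdot\rangle$ for the $\mu_1$-average, Corollary~\ref{cor:vol} gives
\begin{equation}\label{eq:mean}
\langle\dot\sigma_1\rangle=\langle\dot\sigma_2\rangle=1 .
\end{equation}

The orbits of the first system through a point of $X$ form a Lagrangian sphere, with tangent planes $V_1(t)$. On these spheres we write $h^*\F=\varrho\,dv$, where $dv$ is the round measure. This defines a continuous function $\varrho$ on $S_1M$. Applying Theorem~\ref{thm:ineq} to the image of each sphere and integrating over $M$, we get
\begin{equation}\label{eq:upper}
\langle\varrho\rangle\le1 .
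\end{equation}

\begin{lemma}\label{lem:lower}
Wherever $\sigma_1$ and $\sigma_2$ are differentiable in $t$, we have $\varrho\ge(\dot\sigma_1\dot\sigma_2)^{-1/2}$. The inequality is strict if $\sigma_1<\sigma_2$.
\end{lemma}

\begin{proof}
By \eqref{eq:V}, $dv$ is the area element of $\dot S_1(t)$. Suppose first that $\sigma_1<\sigma_2$. Choose a non-zero $y_j\in\ker(S_2(\sigma_j)-S_1(t))$, and let $J_j$ be the corresponding Jacobi field of the second system. The vectors $y_1,y_2$ are independent, because $S_2(\sigma_2)-S_2(\sigma_1)$ is definite. Differentiating the simple root $\sigma_j$ gives
\[
\dot S_1(t)(y_j,y_j)=\dot\sigma_j\,\dot S_2(\sigma_j)(y_j,y_j)=\dot\sigma_j\,|J_j'(\sigma_j)|^2 .
\]
Lemma~\ref{lem:point} and Hadamard's inequality now yield
\[
\F(J_1\wedge J_2)>\prod_{j=1}^2\Big(\frac{\dot S_1(t)(y_j,y_j)}{\dot\sigma_j}\Big)^{1/2}\ge\frac{dv(y_1\wedge y_2)}{(\dot\sigma_1\dot\sigma_2)^{1/2}} .
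\]

Suppose next that $\sigma_1=\sigma_2=\sigma$ at $t$. The left and right derivatives of each $\sigma_j$ are the two eigenvalues of $\dot S_1(t)$ relative to $\dot S_2(\sigma)$. Differentiability forces $\dot S_1(t)=\dot\sigma_j\dot S_2(\sigma)$ for $j=1,2$. Here $\F$ is the area element of $\dot S_2(\sigma)$, so $\varrho=(\dot\sigma_1\dot\sigma_2)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
By \eqref{eq:upper}, Lemma~\ref{lem:lower}, Jensen's inequality and \eqref{eq:mean},
\[
1\ge\langle\varrho\rangle\ge\big\langle(\dot\sigma_1\dot\sigma_2)^{-1/2}\big\rangle\ge\Big\langle\frac{2}{\dot\sigma_1+\dot\sigma_2}\Big\rangle\ge1 .
\]
Equality holds throughout. Hence $\sigma_1=\sigma_2=:\sigma$ and $\dot\sigma=1$ almost everywhere. By continuity, $\Psi=\Psi_1=\Psi_2$ is a time-preserving conjugacy, and
\begin{equation}\label{eq:vert}
dh(V_1(t))=V_2(\sigma(t))\qquad\text{along every orbit.}
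\end{equation}

A conjugacy maps strong stable leaves to strong stable leaves. On the universal cover, these project diffeomorphically onto the stable leaves of $\G_i$. As $h$ is $C^1$, the map $\Psi$ has continuous derivatives along strong stable leaves. The same holds along strong unstable leaves and along orbits. These three foliations are complementary, so $\Psi$ is $C^1$.

Lift $\Psi$ to the universal cover, and restrict $\pi\circ\Psi$ to a fiber of $S_1X$. By \eqref{eq:vert}, its differential at $v$ takes values in the line spanned by $\Psi(v)$. If this differential were non-zero somewhere, it would have rank one on an open set. By the rank theorem, a smaller open set would be mapped onto a $C^1$ arc, with $\Psi(v)$ a unit tangent vector to this arc. Then $\Psi$ would be constant on the level curves of $\pi\circ\Psi$, which contradicts injectivity.

Thus $\pi\circ\Psi=\phi\circ\pi$ for a $\Gamma$-equivariant $C^1$ map $\phi\colon X\to X$. Differentiating along the flow gives $d\phi(v)=\Psi(v)$. So $\phi$ is an isometry from $g_1$ to $g_2$, and in particular it is smooth. It descends to a diffeomorphism of $M$, which is homotopic to the identity because $M$ is aspherical. Since $\phi$ maps orbits to orbits, it intertwines the Lorentz forces, and $\alpha_1-\phi^*\alpha_2$ is closed. The equality of the spectra shows that this form integrates to zero over every $\gamma_c$, so it is exact.
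\end{proof}

\section{Rigidity on Surfaces}\label{sec:2d}

On a closed oriented surface, the following two results are available for Anosov magnetic systems.
\begin{enumerate}[(A)]
\item If two flows are related by a smooth orbit equivalence isotopic to the identity, then $\phi^*g_2$ is conformal to $g_1$ for some diffeomorphism $\phi$ isotopic to the identity \cite{EC24}.
\item If two exact systems have conformal metrics and the same marked action spectrum, then the metrics are equal and the $1$-forms differ by an exact form \cite{BMTR26}.
\end{enumerate}
It remains to produce the orbit equivalence in (A) from the action spectrum.

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
An Anosov flow on $SM$ forces the genus to be at least two, so Section~\ref{sec:reg} applies. The stable leaves in $\G_i$ are curves. On the leaf through $\gamma$, take a coordinate along the leaf in the chart at time $m$, normalize its derivative at $\gamma$, and let $m\to\infty$. The limit is the non-stationary linearizing parameter of the leaf, which is smooth with uniform bounds. In these charts $dh$ is uniformly continuous and uniformly invertible, while a fixed piece of leaf shrinks to a point. Hence $h$ is linear in the linearizing parameters. The same holds on unstable leaves, and Journ\'e's lemma \cite{Jou88} shows that $h$ is smooth. By Corollary~\ref{cor:vol}, it is covered by a smooth orbit equivalence $\Psi$.

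Identify $S_1M$ and $S_2M$ radially with the unit tangent bundle of a hyperbolic metric. Let $H_i(v)$ be the hyperbolic direction from $\pi(v)$ to the forward endpoint of the orbit of $v$ in the $i$-th system. Replacing the endpoint by the position at time $T\in(0,\infty]$ shows that $H_i$ is homotopic to the identity. The vectors $H_2(\Psi v)$ and $H_1(v)$ point to the same boundary point, so sliding the footpoint gives a homotopy from $H_2\circ\Psi$ to $H_1$. Thus $\Psi$ is homotopic to the identity, and it is isotopic to the identity by Waldhausen's theorem \cite{Wal68}.

By (A), $\phi^*g_2$ is conformal to $g_1$ for some $\phi$ isotopic to the identity. The systems $(g_1,\alpha_1)$ and $(\phi^*g_2,\phi^*\alpha_2)$ have the same marked action spectrum, and (B) finishes the proof.
\end{proof}

\begin{thebibliography}{AdSMRT24}

\bibitem[Ain15]{Ain15} G. Ainsworth, \emph{The magnetic ray transform on Anosov surfaces}, Discrete Contin. Dyn. Syst. 35 (2015), 1801--1816.

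\bibitem[Ass24]{Ass24} V. Assenza, \emph{Magnetic curvature and existence of a closed magnetic geodesic on low energy levels}, Int. Math. Res. Not. (2024).

\bibitem[AdSMRT24]{AdSMRT24} V. Assenza, J. de Simoi, J. Marshall Reber and I. Terek, \emph{Marked length spectrum rigidity for Anosov magnetic surfaces}, arXiv:2409.20545.

\bibitem[AMRT25]{AMRT25} V. Assenza, J. Marshall Reber and I. Terek, \emph{Magnetic flatness and E. Hopf's theorem for magnetic systems}, Comm. Math. Phys. 406 (2025).

\bibitem[BP07]{BP07} L. Barreira and Y. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[Bea26]{Bea26} L.-B. Beaufort, \emph{Tensor tomography and frame flow ergodicity for magnetic flows in higher dimensions}, arXiv:2604.12495.

\bibitem[BMTR26]{BMTR26} L.-B. Beaufort, S. Mu\~noz-Thon and S. Richardson, \emph{Marked magnetic action rigidity}, arXiv:2604.08262.

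\bibitem[BCG95]{BCG95} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BK85]{BK85} K. Burns and A. Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985), 307--317.

\bibitem[BP02]{BP02} K. Burns and G. P. Paternain, \emph{Anosov magnetic flows, critical values and topological entropy}, Nonlinearity 15 (2002), 281--314.

\bibitem[Cro90]{Cro90} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem[vdDM96]{vdDM96} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem[EC24]{EC24} J. Echevarr\'ia Cuesta, \emph{Smooth orbit equivalence rigidity for dissipative geodesic flows}, arXiv:2406.00607.

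\bibitem[EH10]{EH10} H. Edelsbrunner and J. Harer, \emph{Computational topology: an introduction}, American Mathematical Society, 2010.

\bibitem[FO87]{FO87} J. Feldman and D. Ornstein, \emph{Semi-rigidity of horocycle flows over compact surfaces of variable negative curvature}, Ergodic Theory Dynam. Systems 7 (1987), 49--72.

\bibitem[GRH23]{GRH} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher-dimensional contact Anosov flows}, Ukra\"in. Mat. Zh. 75 (2023).

\bibitem[GL19]{GL19} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019), 321--344.

\bibitem[GLP25]{GLP25} C. Guillarmou, T. Lefeuvre and G. P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. 174 (2025).

\bibitem[Ham99]{Ham99} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999), 90--140.

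\bibitem[Jou88]{Jou88} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[Kle92]{Kle92} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. 108 (1992), 37--47.

\bibitem[Liv04]{Liv04} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004), 1275--1312.

\bibitem[MTR25]{MTR25} S. Mu\~noz-Thon and S. Richardson, \emph{Guillarmou's normal operator for magnetic and thermostat flows}, arXiv:2512.23106.

\bibitem[Ota90]{Ota90} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990), 151--162.

\bibitem[Ota92]{Ota92} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992), 441--456.

\bibitem[PP94]{PP94} G. P. Paternain and M. Paternain, \emph{On Anosov energy levels of convex Hamiltonian systems}, Math. Z. 217 (1994), 367--376.

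\bibitem[Paw85]{Paw85} W. Paw\l ucki, \emph{Quasi-regular boundary and Stokes' formula for a sub-analytic leaf}, Lecture Notes in Math. 1165, Springer, 1985, 235--252.

\bibitem[Rue79]{Rue79} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979), 27--58.

\bibitem[Sig72]{Sig72} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972), 31--37.

\bibitem[Wal68]{Wal68} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
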